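\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\cont}{\mathfrak{c}}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\norm}[1]{\left\|{#1}\right\|}
\newcommand{\duality}[1]{\left\langle{#1}\right\rangle}
\newcommand{\lipfree}[1]{\mathcal{F}({#1})}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

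\title[RNP does not imply strictly convex renormability]{The Radon--Nikod\'ym property does not imply strictly convex renormability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct, in ZFC, a Banach space with the Radon--Nikod\'ym property that has no equivalent strictly convex norm and no equivalent Kadec--Klee norm. This solves in the negative the longstanding problem of whether the Radon--Nikod\'ym property yields a locally uniformly rotund renorming. It also shows that a $\sigma$-fragmentable Banach space need not have a countable cover by sets of small local diameter.
The space is generated by the points of a well-founded ordered set with a strong partition property. The Radon--Nikod\'ym property is obtained first below a single point, by induction on the rank, and then for the whole space, by a martingale argument.
Finally, we prove that no such example can be a Lipschitz-free space: every Lipschitz-free space has an equivalent locally uniformly rotund norm.
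\end{abstract}

\subjclass[2020]{Primary 46B03, 46B22; Secondary 46B26, 03E02}
\keywords{Radon--Nikod\'ym property, strictly convex norm, LUR norm, Kadec norm, $\sigma$-fragmentability, Lipschitz-free space.}
\maketitle

\section*{AI disclosure statement}

The results, proofs and text of this manuscript were produced by an AI system (Claude, by Anthropic). They have not yet been checked by a human referee.

\section{Introduction}

A norm on a Banach space $X$ is \emph{strictly convex} if its unit sphere contains no nondegenerate segment. It is \emph{locally uniformly rotund} (LUR) if $x_n\to x$ whenever $\norm{x_n}=\norm{x}=1$ and $\norm{x_n+x}\to2$. The space $X$ has the \emph{Radon--Nikod\'ym property} (RNP) if each of its nonempty bounded subsets has slices of arbitrarily small diameter. The last two conditions are the classical sources of strongly exposed points: under either of them, the unit ball is the closed convex hull of such points. Strongly exposed points lie in every isometric predual of $X^*$ \cite[Lemma~2.3]{ACV}, so both conditions make $X$ a strongly unique predual; see \cite{Godefroy}. The same principle is a key step in the recent theorem of Aliaga, C\'uth and Vico \cite{ACV} that Lipschitz-free spaces are strongly unique preduals, which was the starting point of this work.

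In this paper we consider the problem of whether the RNP is, up to renorming, a special case of local uniform rotundity. Does every space with the RNP have an equivalent LUR norm, or at least an equivalent strictly convex or Kadec norm? This is a longstanding problem of renorming theory; see \cite[Chapter~6]{MOTV}. Our main result answers all three questions in the negative.

\begin{theorem}\label{thm:main}
There is a Banach space $X$ with the Radon--Nikod\'ym property such that every continuous convex function on $X$ is constant on some nondegenerate segment. In particular, $X$ has no equivalent strictly convex norm. Moreover, $X$ has no equivalent Kadec--Klee norm, it has cotype $q$ for every $q>2$, and its density is at most $2^{\cont}$.
\end{theorem}

Thus $X$ is a strongly unique predual under every equivalent norm, but there is no bounded injective operator from $X$ into a strictly convex space. In particular, $X$ does not inject into any $c_0(\Gamma)$ and has no Markushevich basis. For the failure of LUR renormability, a smaller space suffices.

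\begin{theorem}\label{thm:sld}
There is a Banach space $X$ with the Radon--Nikod\'ym property and density at most $\cont$ such that, whenever $X=\bigcup_{n\geq1}X_n$, some $X_n$ contains a point $x$ and a sequence $(x_k)$ that converges weakly to $x$ and satisfies $\norm{x_k-x}\geq1$ for all $k$.

Consequently, $X$ is $\sigma$-fragmentable but has no countable cover by sets of small local diameter, no equivalent Kadec norm and no equivalent LUR norm.
\end{theorem}

The two covering properties in this statement were introduced by Jayne, Namioka and Rogers \cite{JNR}. To the best of our knowledge, it was also open whether they are equivalent for Banach spaces, and whether $\sigma$-fragmentability yields a Kadec renorming.

The earlier results on the problem were mostly positive. LUR renormings exist for separable spaces and, more generally, for weakly compactly generated spaces; see \cite{DGZ}. Fabian and Godefroy \cite{FG} proved that they exist for all dual spaces with the RNP. Molt\'o, Orihuela, Troyanski and Valdivia \cite{MOTV00} proved that a space with the RNP is LUR renormable as soon as it has a Kadec norm. In the other direction, Plichko and Yost \cite{PY} showed that the RNP does not imply the separable complementation property, so the method of projectional resolutions is not available in general. The standard spaces without strictly convex renormings are $\ell_\infty(\Gamma)$ for uncountable $\Gamma$ \cite{Day}, $\ell_\infty/c_0$ \cite{Bourgain} and Haydon's spaces of continuous functions on trees \cite{Haydon90,Haydon99}. They all contain $c_0$ and so fail the RNP.

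A natural place to look for a counterexample is the class of Lipschitz-free spaces. For complete $M$, the space $\lipfree M$ has the RNP exactly when $M$ is purely $1$-unrectifiable \cite{AGPP}, and this gives a large supply of nonseparable spaces with the RNP. We show in the appendix that no counterexample arises this way.

\begin{theorem}\label{thm:free}
For every metric space $M$, the Lipschitz-free space $\lipfree M$ has an equivalent LUR norm.
\end{theorem}

This was known when $\lipfree M$ is a Plichko space, for instance when $M$ is a Plichko Banach space \cite{HQ}.

Our space is still built like a Lipschitz-free space, as a completion of the finitely supported measures on a set $V$ with respect to a family of test functions. The set $V$ is ordered, and each point is the weak limit of any sequence of its children in general position. The plan of attack is borrowed from Haydon \cite{Haydon90,Haydon99}: an equivalent norm induces a colouring of $V$, and one looks for a point with many children of its own colour. On a tree, this needs infinite branches, which destroy the RNP. We use instead a well-founded order in which a point may have infinitely many parents, and prove a partition theorem for it (Theorem~\ref{thm:fan}). That finiteness conditions on an order need not yield countable decompositions goes back to Perles \cite{Perles}, and the last step of our proof is a variant of the classical free set argument for set mappings \cite{EHMR}.

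We prove the RNP first for the part of the space lying below one point (Proposition~\ref{prop:cone}). That part of $V$ is a well-founded tree, so induction applies. The general case (Theorem~\ref{thm:rnp}) follows because a divergent martingale would have to visit many such trees in succession, and this forces its norm to grow.

The paper is organized as follows. Section~\ref{sec:prelim} collects the known results that we use. Section~\ref{sec:fans} constructs the ordered set, and Section~\ref{sec:space} the Banach space. The RNP is established in Section~\ref{sec:rnp}, and Theorems~\ref{thm:main} and~\ref{thm:sld} are deduced in Section~\ref{sec:proofs}. The appendix contains the proof of Theorem~\ref{thm:free}.

\section{Preliminaries}\label{sec:prelim}

All Banach spaces are real, $B_X$ is the closed unit ball of $X$, and $\cont$ is the cardinality of the continuum. Cardinals are identified with initial ordinals, and $\lambda^+$ is the successor of the cardinal $\lambda$. If $\lambda$ is infinite, every subset of $\lambda^+$ of cardinality at most $\lambda$ is bounded in $\lambda^+$.

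\subsection{Renormings}

A norm is \emph{Kadec} if the weak and norm topologies agree on its unit sphere, and \emph{Kadec--Klee} if they have the same convergent sequences there.

A Banach space $X$ has a \emph{countable cover by sets of small local diameter} if, for each $\ep>0$, we can write $X=\bigcup_{n\geq 1}X_n$ so that every point of $X_n$ has a relative weak neighbourhood in $X_n$ of diameter less than $\ep$. It is \emph{$\sigma$-fragmentable} if we only ask that every nonempty subset of $X_n$ have a nonempty relatively weakly open subset of diameter less than $\ep$. LUR norms are Kadec, and a Kadec norm yields a countable cover by sets of small local diameter \cite{JNR,MOTV}. A space with the RNP is $\sigma$-fragmentable, as one sees by taking $X_n=nB_X$.

A point $x\in B_X$ is \emph{quasi-denting} if, for every $\ep>0$, it lies in an open slice of $B_X$ that can be covered by finitely many sets of diameter less than $\ep$. The next result is needed only in the appendix.

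\begin{theorem}[Troyanski \cite{Troyanski}; see also \cite{GOOT}]\label{thm:troyanski}
If every point of the unit sphere of a Banach space is quasi-denting, then the space has an equivalent LUR norm.
\end{theorem}

\subsection{The Radon--Nikod\'ym property}

We use the following standard results.

\begin{fact}\label{fact:rnp}\hfill
\begin{enumerate}[label=\textup{(\roman*)}]
\item A Banach space $X$ has the RNP if and only if every uniformly bounded $X$-valued martingale, adapted to an increasing sequence of finite $\sigma$-algebras, converges in $L_1(X)$.
\item The RNP is preserved by isomorphisms, closed subspaces and arbitrary $\ell_1$-sums.
\item If $X$ is the closed linear span of an unconditional family and contains no copy of $c_0$, then $X$ has the RNP.
\end{enumerate}
\end{fact}

For (i) and (ii), see \cite[Chapters~III and~V]{DU}. In (iii), every countable subfamily is boundedly complete by James' theorem, and so it spans a space isomorphic to a separable dual \cite[Sections~1.b and~1.c]{LT}. Separable duals have the RNP, and the RNP is separably determined \cite[Chapter~III]{DU}.

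\section{Monochromatic fans}\label{sec:fans}

Fix an infinite cardinal $\lambda$. We define sets $V_\xi$ by recursion on $\xi<\lambda^+$, together with a \emph{rank} $\rho(u)<\lambda^+$ and a set of \emph{ancestors} $A(u)$ for each of their elements $u$. The set $V_\xi$ consists of all triples $u=(\xi,\alpha,S)$ such that $\alpha<\lambda^+$, $S\subset\bigcup_{\eta<\xi}V_\eta$, and
\begin{equation}\label{eq:admissible}
\begin{gathered}
|S|\leq\lambda,\qquad \rho(p)>\alpha\ \text{ for all }p\in S,\\
A(p)\cap A(p')=\varnothing\ \text{ for all distinct }p,p'\in S.
\end{gathered}
\end{equation}
The set $S$ may be empty. For such a triple we put
\[
\rho(u)=\alpha,\qquad A(u)=\{u\}\cup\bigcup_{p\in S}A(p).
\]
The members of $S$ are the \emph{parents} of $u$, and $u$ is a \emph{child} of each of them. Note that $u$ counts as its own ancestor.

Let $V=\bigcup_{\xi<\lambda^+}V_\xi$. For $v\in V$, let $C(v)$ be the set of children of $v$, and let
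\[
T(v)=\{u\in V: v\in A(u)\}
\]
be the \emph{cone} below $v$. For $F\subset V$, put $T(F)=\bigcup_{v\in F}T(v)$.

\begin{lemma}\label{lem:order}\hfill
\begin{enumerate}[label=\textup{(\roman*)}]
\item $|V|\leq2^\lambda$, and $|A(u)|\leq\lambda$ for every $u\in V$.
\item We have $u\in T(v)$ if and only if there are $n\geq0$ and points $u=u_0,u_1,\dots,u_n=v$, each of them a child of the next. In that case $\rho(u)<\rho(v)$ unless $u=v$.
\item If $\alpha<\lambda^+$ and $S\subset V$ satisfy \eqref{eq:admissible}, then there are $\lambda^+$ points of rank $\alpha$ whose set of parents is $S$.
\item $T(v)$ is the disjoint union of $\{v\}$ and the cones $T(u)$, $u\in C(v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (i) and (ii) follow by induction on the stage $\xi$, using $\lambda^+\leq2^\lambda=(2^\lambda)^\lambda$. In (iii), we have $S\subset\bigcup_{\eta<\xi}V_\eta$ for all sufficiently large $\xi<\lambda^+$, and each such $\xi$ gives a point $(\xi,\alpha,S)$.

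In view of (ii), to prove (iv) it remains to show that distinct children $u,u'$ of $v$ have disjoint cones. If they do not, choose $w\in T(u)\cap T(u')$ of least stage.

Suppose that $w=u$. Then $u'\in A(p)$ for some parent $p$ of $u$, and hence $v\in A(p)$. As $v$ is also a parent of $u$, condition \eqref{eq:admissible} gives $p=v$. So $u'\in A(v)$, which contradicts $\rho(u')<\rho(v)$. The case $w=u'$ is symmetric.

In the remaining case, $u\in A(p)$ and $u'\in A(p')$ for some parents $p,p'$ of $w$. Both $A(p)$ and $A(p')$ contain $v$, so $p=p'$. Then $p\in T(u)\cap T(u')$ has smaller stage than $w$, a contradiction.
\end{proof}

\begin{definition}
A \emph{fan} at $v\in V$ is a set $L\subset C(v)$ such that $A(u)\cap A(u')=A(v)$ for all distinct $u,u'\in L$.
\end{definition}

\begin{theorem}\label{thm:fan}
For every colouring $c$ of $V$ with at most $\lambda$ colours, there are $v\in V$ and a fan $L$ at $v$ such that $|L|\geq\lambda$ and $c(u)=c(v)$ for all $u\in L$.
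\end{theorem}

\begin{proof}
Call a colour \emph{rich} if, for every $\alpha<\lambda^+$ and every $D\subset V$ with $|D|\leq\lambda$, some point $v$ of that colour satisfies $\rho(v)\geq\alpha$ and $A(v)\cap D=\varnothing$. For each colour that is not rich, fix a pair $(\alpha,D)$ witnessing this. Let $\alpha_0<\lambda^+$ be an upper bound for these ordinals, and let $D_0$ be the union of these sets. Then $|D_0|\leq\lambda$, and
\begin{equation}\label{eq:rich}
\rho(v)\geq\alpha_0\ \text{ and }\ A(v)\cap D_0=\varnothing
\quad\Longrightarrow\quad c(v)\text{ is rich}.
\end{equation}
By Lemma~\ref{lem:order}(iii), some point outside $D_0$ has rank $\alpha_0$ and no parents. So rich colours exist. List them as $(c_i)_{i<\lambda}$, with repetitions if necessary.

We now choose points $v_{i,j}$, for $i<\lambda$ and $j<\lambda^+$, such that $c(v_{i,j})=c_i$, $\rho(v_{i,j})>\alpha_0$, and the sets $A(v_{i,j})$ are disjoint from each other and from $D_0$. This is done by recursion along a well-ordering of $\lambda\times\lambda^+$ of type $\lambda^+$. At each step at most $\lambda$ points have to be avoided, and this is possible because $c_i$ is rich.

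For each function $s:\lambda\to\lambda^+$, use Lemma~\ref{lem:order}(iii) to choose a point $u_s\notin D_0$ of rank $\alpha_0$ whose set of parents is $\{v_{i,s(i)}:i<\lambda\}$. Distinct functions give distinct points, and $c(u_s)$ is rich by \eqref{eq:rich}.

For $i<\lambda$ and $j<\lambda^+$, let $\LL_{i,j}$ be a family of functions $s:\lambda\to\lambda^+$ that is maximal with respect to the following two conditions:
\begin{itemize}
\item every $s\in\LL_{i,j}$ satisfies $s(i)=j$ and $c(u_s)=c_i$;
\item any two distinct members of $\LL_{i,j}$ differ at every coordinate other than $i$.
\end{itemize}
The points $u_s$ belong to none of the sets $A(v_{i',j'})$, because their rank is too small. Hence $\{u_s:s\in\LL_{i,j}\}$ is a fan at $v_{i,j}$, and its members have the colour of $v_{i,j}$. It is therefore enough to show that some $\LL_{i,j}$ has at least $\lambda$ elements. Suppose that none does. Then each of the sets
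\[
\Psi_i(j)=\{t(i'):t\in\LL_{i,j},\ i'<i\}\subset\lambda^+
\]
has cardinality less than $\lambda$.

We claim that for every $i<\lambda$ there is $\gamma_i<\lambda^+$ with the following property:
\begin{equation}\label{eq:gap}
\text{for each $\beta<\lambda^+$ there are arbitrarily large $j<\lambda^+$ with $\Psi_i(j)\cap[\gamma_i,\beta)=\varnothing$.}
\end{equation}
Otherwise, for every $\gamma<\lambda^+$ there would be $\beta<\lambda^+$ such that $\Psi_i(j)$ meets $[\gamma,\beta)$ for all sufficiently large $j$. By recursion we would obtain $\lambda$ pairwise disjoint intervals of this kind. For large enough $j$, the set $\Psi_i(j)$ would meet all of them, which is impossible. This proves the claim.

Let $\gamma=\sup_{i<\lambda}\gamma_i<\lambda^+$. We define a function $s:\lambda\to[\gamma,\lambda^+)$ by recursion. Given $s(i')$ for all $i'<i$, take $\beta<\lambda^+$ greater than all these values. By \eqref{eq:gap}, we can choose $s(i)\geq\gamma$ such that
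\begin{enumerate}[label=\textup{(\alph*)}]
\item $\Psi_i(s(i))\cap[\gamma_i,\beta)=\varnothing$, and
\item $s(i)>t(i)$ whenever $i'<i$ and $t\in\LL_{i',s(i')}$.
\end{enumerate}
Here we use that (b) involves at most $\lambda$ ordinals $t(i)$.

Since $c(u_s)$ is rich, it equals $c_i$ for some $i<\lambda$. Let $t\in\LL_{i,s(i)}$. If $i'<i$, then $t(i')\in\Psi_i(s(i))$, so $t(i')\neq s(i')$ by (a). If $i'>i$, then $t(i')\neq s(i')$ by (b), applied at step $i'$. Thus $s$ differs from every member of $\LL_{i,s(i)}$ at every coordinate other than $i$. So $s$ does not belong to $\LL_{i,s(i)}$ and can be added to it, contradicting maximality.
\end{proof}

\section{The Banach space}\label{sec:space}

We keep the cardinal $\lambda$ and the set $V$ from Section~\ref{sec:fans}.

\begin{definition}
Let $m\geq1$ be an integer. A function $f:V\to\RR$ is \emph{$m$-stable at $v\in V$} if there is a set $F\subset V$ such that $|F|\leq m$, $v\notin T(F)$, and
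\[
f(u)=f(v)\qquad\text{for all }u\in C(v)\setminus T(F).
\]
We call $F$ an \emph{exceptional set} for $f$ at $v$. We denote by $\KK_m$ the set of all functions $f:V\to[-1,1]$ that are $m$-stable at every point of $V$ and vanish outside the union of some family of at most $m$ cones.
\end{definition}

The sets $\KK_m$ are symmetric and increase with $m$.

\begin{lemma}\label{lem:K}\hfill
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $|F|\leq m$, then $\one_{T(F)}\in\KK_m$.
\item Let $f_i\in\KK_{m_i}$ for $i=1,\dots,n$, and let $\varphi:[-1,1]^n\to[-1,1]$ be any function with $\varphi(0)=0$. Then $\varphi(f_1,\dots,f_n)\in\KK_{m_1+\dots+m_n}$.
\item If $f:V\to[-1,1]$ vanishes outside $T(v)$ and is $m$-stable at every point of $T(v)$, then $f\in\KK_m$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), the empty set is exceptional at each point of $T(F)$, because the children of such a point belong to $T(F)$. At all other points, $F$ is exceptional. For (ii), take the union of the exceptional sets at each point, and the union of the supporting families of cones. For (iii), the set $\{v\}$ is exceptional at each point outside $T(v)$.
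\end{proof}

Let $c_{00}(V)$ be the space of finitely supported functions on $V$, with unit vectors $e_v$, and write $\duality{f,x}=\sum_vf(v)x(v)$. For $x\in c_{00}(V)$ and $k\geq0$, define
\[
\norm{x}_k=\sup\{\duality{f,x}:f\in\KK_{2^k}\},\qquad
\norm{x}=\sum_{k=0}^\infty\frac{\norm{x}_k}{(k+1)^2}.
\]
The series converges because $\norm x_k\leq\sum_v|x(v)|$. If $x\neq0$ and $w$ has least rank in the support of $x$, then $\duality{\one_{T(w)},x}=x(w)\neq0$. Hence $\norm\cdot$ is a norm.

Let $X$ be the completion of $c_{00}(V)$ in this norm. Its density is at most $2^\lambda$. The seminorms $\norm\cdot_k$ and the functionals $f\in\bigcup_m\KK_m$ extend continuously to $X$, and both formulas above remain valid for $x\in X$. Since $k+j+1\leq(j+1)(k+1)$, we have
\begin{equation}\label{eq:shift}
\norm{x}_j\leq\sum_{k=0}^\infty\frac{\norm{x}_{k+j}}{(k+1)^2}\leq(j+1)^2\norm{x}\qquad(x\in X,\ j\geq0).
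\end{equation}

For a finite set $F\subset V$ and $x\in c_{00}(V)$, put $P_Fx=\one_{T(F)}\,x$. Choose $j$ with $2^j\geq1+|F|$. If $f\in\KK_{2^k}$, then $f\one_{T(F)}\in\KK_{2^{k+j}}$ by Lemma~\ref{lem:K}, so $\norm{P_Fx}_k\leq\norm x_{k+j}$. By \eqref{eq:shift}, $P_F$ extends to a bounded projection on $X$. We write $P_v$ for $P_{\{v\}}$. Its range is
\[
X_v=\overline{\operatorname{span}}\,\{e_u:u\in T(v)\}.
\]

\begin{lemma}\label{lem:weak}
Let $u_1,u_2,\dots$ be distinct members of a fan at $v$. Then $e_{u_n}\to e_v$ weakly, and $\norm{e_{u_n}-e_v}\geq1$ for all $n$.
\end{lemma}

\begin{proof}
Let $f\in\KK_{2^k}$, and let $F$ be an exceptional set for $f$ at $v$ with $|F|\leq 2^k$. Then $F\cap A(v)=\varnothing$, so each point of $F$ is an ancestor of at most one member of the fan. Hence $f(u_n)=f(v)$ for all but at most $2^k$ indices $n$. It follows that
\[
\Big\|e_v-\frac1n\sum_{i=1}^ne_{u_i}\Big\|_k\leq2\min\Big\{1,\frac{2^k}n\Big\}.
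\]
By dominated convergence, these averages tend to $e_v$ in norm. The same holds for every subsequence of $(u_n)$, which gives weak convergence. Finally, $\one_{T(u_n)}\in\KK_1$ takes the value $1$ on $e_{u_n}-e_v$.
\end{proof}

\begin{lemma}\label{lem:cotype}
The space $X$ has cotype $q$ for every $q>2$. In particular, it contains no copy of $c_0$.
\end{lemma}

\begin{proof}
We use the classical device of Riesz products. Let $n=2^j$, let $x_1,\dots,x_n\in c_{00}(V)$ and $f_1,\dots,f_n\in\KK_{2^k}$, and let $\ep_1,\dots,\ep_n$ be independent random signs. Put
\[
g=\frac1{\sqrt{\mathrm e}}\operatorname{Im}\prod_{l=1}^n\Big(1+\frac{\mathrm i\,\ep_lf_l}{\sqrt n}\Big).
\]
Since $(1+1/n)^{n/2}\leq\sqrt{\mathrm e}$, Lemma~\ref{lem:K}(ii) gives $g\in\KK_{2^{k+j}}$ for every choice of signs. Also $\EE(\ep_lg)=f_l/\sqrt{\mathrm en}$. Therefore
\[
\sum_{l}\duality{f_l,x_l}=\sqrt{\mathrm en}\;\EE\Big\langle g,\sum_l\ep_lx_l\Big\rangle\leq\sqrt{\mathrm en}\;\EE\Big\|\sum_l\ep_lx_l\Big\|_{k+j}.
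\]
Take the supremum over $f_1,\dots,f_n$, divide by $(k+1)^2$, and sum over $k$. By \eqref{eq:shift},
\[
\sum_{l=1}^n\norm{x_l}\leq\sqrt{\mathrm en}\,(1+\log_2n)^2\;\EE\Big\|\sum_{l=1}^n\ep_lx_l\Big\|.
\]
This inequality extends to $X$, and it shows that no $\ell_q$ with $2<q\leq\infty$ is finitely representable in $X$. By the Maurey--Pisier theorem \cite{MP}, $\ell_{q_0}$ is finitely representable in $X$, where $q_0\in[2,\infty]$ is the infimum of the cotypes of $X$. Hence $q_0=2$.
\end{proof}

\section{Proof of the Radon--Nikod\'ym property}\label{sec:rnp}

We first treat a single cone. This is where we use that ranks are ordinals and that cones are trees.

\begin{proposition}\label{prop:cone}
For every $v\in V$, the space $X_v$ has the RNP.
\end{proposition}

\begin{proof}
We argue by induction on $\rho(v)$, so we may assume that $X_u$ has the RNP for every $u\in C(v)$. Recall from Lemma~\ref{lem:order}(iv) that the cones $T(u)$, $u\in C(v)$, form a partition of $T(v)\setminus\{v\}$.

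We first show that the space
\[
Z=\overline{\operatorname{span}}\,\{e_u-e_v:u\in C(v)\}
\]
has the RNP. Given $f\in\KK_{2^k}$ and signs $(\theta_u)_{u\in C(v)}$, put
\[
g=\frac12\sum_{u\in C(v)}\theta_u\bigl(f(u)-f(v)\bigr)\one_{T(u)}.
\]
This function takes values in $[-1,1]$, vanishes at $v$ and outside $T(v)$, and is constant on each $T(u)$. Any exceptional set for $f$ at $v$ is exceptional for $g$ at $v$. So $g\in\KK_{2^k}$ by Lemma~\ref{lem:K}(iii). Moreover,
\[
\duality{g,e_u-e_v}=\tfrac12\theta_u\duality{f,e_u-e_v}\qquad(u\in C(v)).
\]
Thus the family $(e_u-e_v)_{u\in C(v)}$ is $2$-unconditional for each seminorm $\norm\cdot_k$, and hence for the norm of $X$. By Lemma~\ref{lem:cotype} and Fact~\ref{fact:rnp}(iii), $Z$ has the RNP.

Now let $x\in c_{00}(V)$ be supported on $T(v)$. Put $\sigma_w(x)=\duality{\one_{T(w)},x}$ for $w\in V$, and
\[
z(x)=\sum_{u\in C(v)}\sigma_u(x)(e_u-e_v)\in Z,\qquad
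y_u(x)=P_ux-\sigma_u(x)e_u\in X_u\quad(u\in C(v)).
\]
Only finitely many terms are nonzero. Since $\sigma_v(x)=x(v)+\sum_{u\in C(v)}\sigma_u(x)$, we have
\begin{equation}\label{eq:decomposition}
x=\sigma_v(x)e_v+z(x)+\sum_{u\in C(v)}y_u(x).
\end{equation}

Choose any functions $f_u\in\KK_{2^k}$, $u\in C(v)$, and put
\[
h=\frac12\sum_{u\in C(v)}\bigl(f_u-f_u(u)\bigr)\one_{T(u)}.
\]
Then $h$ takes values in $[-1,1]$. It vanishes outside $T(v)$, at $v$, and at every child of $v$, so it is $2^k$-stable at $v$. If $w\in T(u)$ with $u\in C(v)$, then all children of $w$ lie in $T(u)$, so an exceptional set for $f_u$ at $w$ is exceptional for $h$ at $w$. By Lemma~\ref{lem:K}(iii), $h\in\KK_{2^k}$. Hence
\[
\sum_{u\in C(v)}\duality{f_u,y_u(x)}=2\duality{h,x}\leq2\norm x_k.
\]
Taking the supremum over the functions $f_u$ and forming the weighted sum over $k$, we obtain
\[
\sum_{u\in C(v)}\norm{y_u(x)}\leq2\norm x.
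\]

We also have $|\sigma_v(x)|\leq\norm x$, so \eqref{eq:decomposition} shows that $x\mapsto z(x)$ is bounded. Therefore the linear map
\[
x\longmapsto\bigl(\sigma_v(x),\,z(x),\,(y_u(x))_{u\in C(v)}\bigr)\in\RR\oplus_1Z\oplus_1\Big(\bigoplus_{u\in C(v)}X_u\Big)_{\ell_1}
\]
is bounded. By \eqref{eq:decomposition} it is also bounded below, so it extends to an isomorphic embedding of $X_v$. Fact~\ref{fact:rnp}(ii) completes the induction.
\end{proof}

Different cones overlap, and one point may lie in infinitely many maximal cones. To pass to the whole space we use the slow growth allowed by \eqref{eq:shift}.

\begin{theorem}\label{thm:rnp}
The space $X$ has the RNP.
\end{theorem}

\begin{proof}
Let $(M_n)$ be a martingale with values in $B_X$, adapted to an increasing sequence $(\Sigma_n)$ of finite $\sigma$-algebras. By Fact~\ref{fact:rnp}(i), we have to show that it is a Cauchy sequence in $L_1(X)$.

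For each $v\in V$, the martingale $(P_vM_n)$ converges in $L_1(X)$ by Proposition~\ref{prop:cone}. For $G=\{v_1,\dots,v_r\}$ we have
\[
P_G=\sum_{i=1}^r\bigl(I-P_{\{v_1,\dots,v_{i-1}\}}\bigr)P_{v_i},
\]
so $(P_GM_n)$ converges in $L_1(X)$ as well. The same is then true when $G$ is a random finite subset of $V$ that takes finitely many values.

We claim that, for each fixed $k\geq0$,
\begin{equation}\label{eq:cauchy}
\lim_{n,n'\to\infty}\EE\norm{M_n-M_{n'}}_k=0.
\end{equation}
Suppose not, and fix $\ep>0$ such that $\EE\norm{M_n-M_{n'}}_k>3\ep$ for pairs of arbitrarily large indices $n,n'$. Put $m=2^k$ and $n_0=0$. We choose by recursion integers $n_1<n_2<\cdots$, random functions $f_t\in\KK_m$, and random sets $F_t\subset V$ with $|F_t|\leq m$. They will satisfy the following conditions: $f_t$ and $F_t$ are constant on the atoms of $\Sigma_{n_t}$, the function $f_t$ vanishes outside $T(F_t)$, and
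\begin{equation}\label{eq:greedy}
\EE\duality{f_t,(I-P_{G_t})M_{n_t}}>\ep,\qquad\text{where }G_t=F_1\cup\dots\cup F_{t-1}.
\end{equation}

Suppose that the choices have been made before step $t$. Then $G_t$ takes finitely many values, so $(P_{G_t}M_n)_n$ converges in $L_1(X)$. Hence there are $n,n'>n_{t-1}$ such that
\[
\EE\norm{(I-P_{G_t})(M_n-M_{n'})}_k>2\ep.
\]
One of these two indices, which we call $n_t$, satisfies $\EE\norm{(I-P_{G_t})M_{n_t}}_k>\ep$. The vector $(I-P_{G_t})M_{n_t}$ is constant on each atom of $\Sigma_{n_t}$. On each atom, choose $f_t\in\KK_m$ that almost attains its $k$-th seminorm, and a set $F_t$ of at most $m$ points such that $f_t$ vanishes outside $T(F_t)$. This gives \eqref{eq:greedy}.

Let $N=2^j$, and put
\[
g_t=f_t\bigl(1-\one_{T(G_t)}\bigr),\qquad g=\sum_{t=1}^Ng_t.
\]
The function $g_t$ vanishes outside $T(F_t)\setminus T(G_t)$, and these sets are pairwise disjoint, so $|g|\leq1$. Moreover, $g$ is a pointwise function of the $2N$ members $f_1,\dots,f_N,\one_{T(F_1)},\dots,\one_{T(F_N)}$ of $\KK_m$, and it is zero where they all vanish. By Lemma~\ref{lem:K}(ii), $g$ belongs to $\KK_{2Nm}=\KK_{2^{k+j+1}}$ at every point of the probability space. Since $g_t$ is $\Sigma_{n_t}$-measurable, the martingale property, \eqref{eq:greedy} and \eqref{eq:shift} yield
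\[
2^j\ep<\sum_{t=1}^N\EE\duality{g_t,M_{n_t}}=\EE\duality{g,M_{n_N}}\leq\EE\norm{M_{n_N}}_{k+j+1}\leq(k+j+2)^2.
\]
This is false for large $j$, and \eqref{eq:cauchy} is proved.

Finally, for each $k$ the sequence $(\EE\norm{M_n}_k)_n$ increases to some number $a_k$, by Jensen's inequality. Monotone convergence gives $\sum_k(k+1)^{-2}a_k\leq1$. Since $\EE\norm{M_n-M_{n'}}_k\leq2a_k$, dominated convergence and \eqref{eq:cauchy} show that
\[
\EE\norm{M_n-M_{n'}}=\sum_{k=0}^\infty\frac{\EE\norm{M_n-M_{n'}}_k}{(k+1)^2}\longrightarrow0\qquad(n,n'\to\infty).\qedhere
\]
\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $X$ be the space constructed with $\lambda=\cont$. It has density at most $2^\cont$, cotype $q$ for all $q>2$ by Lemma~\ref{lem:cotype}, and the RNP by Theorem~\ref{thm:rnp}.

Let $\phi:X\to\RR$ be continuous and convex. Colour each $v\in V$ with the real number $\phi(e_v)$. By Theorem~\ref{thm:fan}, there are $a\in\RR$, a point $v$ and an uncountable fan $L$ at $v$ such that
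\begin{equation}\label{eq:level}
\phi(e_u)=\phi(e_v)=a\qquad\text{for all }u\in L.
\end{equation}
Put $z_u=\frac12(e_u+e_v)$, so that $\phi(z_u)\leq a$. Suppose that this inequality is strict for every $u\in L$. As $L$ is uncountable, there are $\delta>0$ and distinct points $u_1,u_2,\ldots\in L$ with $\phi(z_{u_n})\leq a-\delta$. By Lemma~\ref{lem:weak}, $z_{u_n}\to e_v$ weakly. The set $\{\phi\leq a-\delta\}$ is closed and convex, hence weakly closed, so $\phi(e_v)\leq a-\delta$. This contradicts \eqref{eq:level}.

Thus $\phi(z_u)=a$ for some $u\in L$. A convex function that takes the same value at the endpoints and at the midpoint of a segment is constant on it. So $\phi$ is constant on the segment joining $e_u$ and $e_v$.

If $\phi$ is an equivalent norm, this shows that it is not strictly convex. It is not Kadec--Klee either. Indeed, by \eqref{eq:level} and Lemma~\ref{lem:weak}, one of its spheres contains $e_v$ and a sequence that converges to $e_v$ weakly but not in norm.
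\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sld}]
Let $X$ be the space constructed with $\lambda=\aleph_0$. It has density at most $\cont$, and it has the RNP by Theorem~\ref{thm:rnp}. Given a cover $X=\bigcup_nX_n$, colour each $v\in V$ with the least $n$ such that $e_v\in X_n$. Theorem~\ref{thm:fan} provides $n$, a point $v$ and an infinite fan $L$ at $v$ such that $X_n$ contains $e_v$ and all the vectors $e_u$, $u\in L$. Lemma~\ref{lem:weak} gives the required sequence. In particular, every relative weak neighbourhood of $e_v$ in $X_n$ has diameter at least $1$. The remaining assertions follow from the implications recalled in Section~\ref{sec:prelim}.
\end{proof}

\appendix
\section{Lipschitz-free spaces are LUR renormable}

Let $M$ be a metric space with base point $0$. We write $B$ for the set of $1$-Lipschitz real functions on $M$ that vanish at $0$. It is the unit ball of $\Lip_0(M)=\lipfree M^*$, and the finite linear combinations of point evaluations are dense in $\lipfree M$; see \cite{Weaver}. If $0\in E\subset M$, then $\lipfree E$ is a subspace of $\lipfree M$, and the Hahn--Banach theorem gives
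\begin{equation}\label{eq:distance}
\dist(\nu,\lipfree E)=\sup\{\duality{f,\nu}:f\in B,\ f|_E=0\}\qquad(\nu\in\lipfree M).
\end{equation}
If $f\in B$ and $h\geq0$ is $1$-Lipschitz, then the truncation $[f]_h=\max\{-h,\min\{f,h\}\}$ belongs to $B$. For finite $F\subset M$ and $s>0$, put $h_{F,s}=(s-d(\cdot,F))_+$, with the convention $h_{\varnothing,s}=0$.

For rational $s>0$ and integers $n\geq0$, define seminorms on $\lipfree M$ by
\begin{align*}
p_s(\mu)&=\sup\{\duality{f,\mu}:f\in B,\ |f|\leq s\},\\
q_{n,s}(\mu)&=\sup\{\duality{f,\mu}:f\in B,\ |f|\leq h_{F,s}\text{ for some }F\text{ with }|F|\leq n\},\\
t_s(\mu)&=\sup\{\duality{f,\mu}:f\in B,\ f(x)=0\text{ whenever }d(x,0)\leq s\}.
\end{align*}
They are all dominated by the norm, and every $\mu\in\lipfree M$ satisfies
\begin{equation}\label{eq:limits}
\lim_{s\to0}p_s(\mu)=0,\qquad\lim_{s\to\infty}t_s(\mu)=0,\qquad\lim_{n\to\infty}q_{n,s}(\mu)=p_s(\mu).
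\end{equation}
By density, it suffices to check this when $\mu$ is supported on a finite set $F$. The first two limits are then clear. For the third, note that $[f]_{h_{F,s}}$ agrees with $f$ on $F$ whenever $|f|\leq s$.

Enumerate these countably many seminorms as $(\pi_j)_{j\geq1}$, and define an equivalent norm $N$ on $\lipfree M$ by
\[
N(\mu)^2=\norm\mu^2+\sum_{j\geq1}2^{-j}\pi_j(\mu)^2.
\]

\begin{lemma}\label{lem:compact}
If $N(\mu)=1$, $N(\nu_k)\leq1$ and $N(\mu+\nu_k)\to2$, then the sequence $(\nu_k)$ is relatively compact.
\end{lemma}

\begin{proof}
We have $2N(\mu)^2+2N(\nu_k)^2-N(\mu+\nu_k)^2\to0$. The corresponding expression for each $\pi_j$ is at least $(\pi_j(\mu)-\pi_j(\nu_k))^2\geq0$, and likewise for $\norm\cdot$. It follows that
\begin{equation}\label{eq:convexity}
\pi_j(\nu_k)\to\pi_j(\mu)\quad\text{and}\quad\pi_j(\mu+\nu_k)\to2\pi_j(\mu)\qquad\text{for every }j.
\end{equation}

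Fix $\ep>0$. By \eqref{eq:limits}, there are rational numbers $s>0$ and $R>2s$ with $p_{2s}(\mu)<\ep$ and $t_R(\mu)<\ep$. Let $n\geq0$ be the least integer such that
\begin{equation}\label{eq:least}
q_{n,s}(\mu)>p_s(\mu)-\ep s/R.
\end{equation}
By \eqref{eq:convexity}, we can choose sets $F_k$ with $|F_k|\leq n$, and functions $f_k\in B$ with $|f_k|\leq h_{F_k,s}$, such that $\duality{f_k,\mu+\nu_k}\to2q_{n,s}(\mu)$. Since $q_{n,s}(\nu_k)\to q_{n,s}(\mu)$, both $\duality{f_k,\mu}$ and $\duality{f_k,\nu_k}$ tend to $q_{n,s}(\mu)$.

We claim that there is a finite set $E\ni0$ such that, for all large $k$,
\begin{equation}\label{eq:envelope}
|f_k|\leq(2s-d(\cdot,E))_+.
\end{equation}
If $n=0$, then $f_k=0$ and we take $E=\{0\}$. Otherwise, the number $\gamma=q_{n,s}(\mu)-q_{n-1,s}(\mu)$ is positive by the minimality of $n$. Choose a finite set $E\ni0$ with $\dist(\mu,\lipfree E)<\gamma/4$. Suppose that some $x\in F_k$ satisfies $d(x,E)\geq s$, and let $F'=F_k\setminus\{x\}$. Then $h_{F',s}=h_{F_k,s}$ on $E$, so $f'=[f_k]_{h_{F',s}}$ agrees with $f_k$ on $E$. Hence
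\[
\duality{f_k,\mu}\leq\duality{f',\mu}+\gamma/2\leq q_{n-1,s}(\mu)+\gamma/2=q_{n,s}(\mu)-\gamma/2,
\]
which fails for large $k$. So for large $k$ every point of $F_k$ is within distance $s$ of $E$, and \eqref{eq:envelope} follows.

Let $f\in B$ vanish on $E$, and write
\[
f=[f]_{2s}+g+(f-[f]_R),\qquad\text{where }g=[f]_R-[f]_{2s}.
\]
Each summand is a $1$-Lipschitz function of $f$ that vanishes where $f$ does, so it belongs to $B$. The last one vanishes on the ball of radius $R$ around $0$. Moreover,
\[
|g|\leq R\qquad\text{and}\qquad|g|\leq(d(\cdot,E)-2s)_+.
\]
Take $k$ large enough for \eqref{eq:envelope} to hold. The function $f_k+(s/R)g$ equals $f_k$ where $d(\cdot,E)\leq2s$, and it equals $(s/R)g$ elsewhere. It is therefore bounded by $s$. It is also $1$-Lipschitz, because $d(x,E)\leq2s<d(y,E)$ implies
\[
|f_k(x)|+|g(y)|\leq d(y,E)-d(x,E)\leq d(x,y).
\]
Thus $\duality{f_k,\nu_k}+(s/R)\duality{g,\nu_k}\leq p_s(\nu_k)$. Taking the supremum over $f$ in \eqref{eq:distance}, we get
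\[
\dist(\nu_k,\lipfree E)\leq p_{2s}(\nu_k)+\frac Rs\bigl(p_s(\nu_k)-\duality{f_k,\nu_k}\bigr)+t_R(\nu_k).
\]
By \eqref{eq:convexity} and \eqref{eq:least}, the right-hand side is less than $3\ep$ for large $k$. Since $\lipfree E$ is finite-dimensional and $\ep$ was arbitrary, the bounded sequence $(\nu_k)$ is totally bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
Equip $\lipfree M$ with the norm $N$. Let $N(\mu)=1$, let $\psi$ be a functional of norm one with $\psi(\mu)=1$, and consider the slices
\[
S_k=\{\nu:N(\nu)\leq1,\ \psi(\nu)>1-1/k\},
\]
all of which contain $\mu$. If $\mu$ were not quasi-denting, there would be $\delta>0$ such that no $S_k$ can be covered by finitely many balls of radius $\delta$. We could then choose points $\nu_k\in S_k$ at mutual distances at least $\delta$. But $N(\mu+\nu_k)\geq\psi(\mu+\nu_k)\to2$, which contradicts Lemma~\ref{lem:compact}. So every point of the unit sphere is quasi-denting, and Theorem~\ref{thm:troyanski} provides an equivalent LUR norm.
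\end{proof}

\end{document}
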